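\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}

\def\A{\mathcal A}\def\G{\mathcal G}\def\cH{\mathcal H}\def\O{\mathcal O}
\def\V{\mathcal V}\def\cS{\mathcal S}\def\cZ{\mathcal Z}\def\cQ{\mathcal Q}
\def\B{\mathfrak B}\def\L{\mathfrak L}\def\R{\mathfrak R}\def\W{\mathfrak W}
\def\M{\overline{\mathfrak M}}
\def\C{\mathbb C}\def\P{\mathbb P}\def\Q{\mathbb Q}
\def\Si{\Sigma}\def\lra{\longrightarrow}
\def\vir{\mathrm{vir}}\def\red{\mathrm{red}}\def\GW{\mathrm{GW}}
\def\Ob{\mathrm{Ob}}\def\ev{\mathrm{ev}}\def\Res{\mathrm{Res}}
\def\rk{\operatorname{rk}}\def\Spec{\operatorname{Spec}}

\begin{document}

\title{Natural Cones and Reduced Gromov-Witten Invariants\\ in Arbitrary Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
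\maketitle

\begin{abstract}
\noindent
Zinger showed that the cone of sections of $\O(a)$ has an Euler class over the main
component of the space of genus-one stable maps to $\P^n$.
We extend this to every genus $g\le a$ by passing to finite maps from smoothable reduced curves.
The cone then becomes a vector bundle, and its Euler class computes the reduced invariants of hypersurfaces.
For every projective threefold and every genus, we prove that these reduced invariants
are related to the standard ones by the universal formula expected by Li and Zinger.
We deduce that the Hu-Li conjecture for the quintic is true in genus two and false in genus three,
where we compute the missing term.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

Let $\L=\O(a)\lra\P^n$, and let $Y\subset\P^n$ be a smooth hypersurface of degree $a$.
The vector spaces $H^0(C,f^*\L)$ form a cone over the moduli space $\M_{g,k}(\P^n,d)$ of stable maps.
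In genus zero it is a vector bundle, whose Euler class gives the GW-invariants of $Y$.
In positive genus the dimension of its fibers jumps.
Zinger \cite[Theorem 1.1]{Z1} proved that for $g=1$ the cone still has an Euler class over the
main component $\M^0_{g,k}(\P^n,d)$, the closure of the locus of maps with smooth domains.

Two further theorems make this class useful.
The \emph{hyperplane property} \cite{LZ} says that it computes the reduced genus-one invariants of $Y$.
The \emph{comparison formula} \cite{Z2} says that the reduced and standard invariants of a threefold
differ by a universal multiple of the genus-zero invariant.
Li and Zinger suggested that all three statements have analogues in higher genus
\cite[Subsection 1.1]{LZ}.

Parts of this program have been carried out.
Hu and Li \cite{HL} use a blowup to define the Euler class as a cycle on $\M^0_{g,0}(\P^n,d)$
for all $g$ and $d>2g-2$.
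Cobos Rabano, Mann, Manolache and Picciotto \cite{CMMP} extend their construction to many GIT quotients.
Both papers state the comparison formula as a conjecture.
Beyond genus one, a version of it is known for genus-two quasimaps \cite{LLO}.
Xu \cite{X} defines symplectic reduced invariants in all genera,
and leaves the hyperplane property and the comparison formula open.
On the other hand, Nesterov \cite{N} relates standard invariants of threefolds to unramified invariants,
and Ekholm and Shende \cite{ES} relate those of Calabi-Yau threefolds to counts of bare curves.
They find the same change of variables as in Theorem~\ref{comp_thm} below.
We know of no description of their invariants by Euler classes of these cones.

We obtain all three statements for a single theory.
Let $\R_g$ be the closure, with its reduced structure, of the stack of smooth curves
in the stack of all reduced connected curves of arithmetic genus $g$.
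For a smooth projective variety $X$ and $0\neq\beta\in H_2(X;\mathbb Z)$, let
$$\B_g(X,\beta)=\big\{f:C\lra X \;:\; C\in\R_g,~f\text{ is finite},~f_*[C]=\beta\big\}.$$
These maps are branchvarieties in the sense of Alexeev and Knutson \cite{AK}.
We denote by $\B_{g,k}(X,\beta)$ the $k$-th fiber power of the universal curve.
It is a proper Deligne-Mumford stack with a deformation-invariant virtual class
of the same dimension as that of $\M_{g,k}(X,\beta)$; see Subsection~\ref{B_subs}.
Let $\B^0_{g,k}\subset\B_{g,k}$ be the closure of the locus with smooth domains.

\begin{thm}\label{euler_thm}
Let $n,d,a\ge1$ and $g,k\ge0$, with $a\ge g$.
\begin{enumerate}
\item[(1)] The spaces $H^0(C,f^*\L)$ form a vector bundle $\V\lra\B_{g,k}(\P^n,d)$ of rank $da+1-g$.
\item[(2)] If $\iota:Y\lra\P^n$ is a smooth hypersurface of degree $a$, then
$$\iota_*[\B_{g,k}(Y,d)]^{\vir}=e(\V)\cap[\B_{g,k}(\P^n,d)]^{\vir}.$$
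The same holds for complete intersections whose equations all have degree at least $g$.
\item[(3)] If $d>2g-2$, there is a stack with proper birational morphisms to $\B^0_{g,k}(\P^n,d)$
and to $\M^0_{g,k}(\P^n,d)$ on which the pullback of $\V$ is a desingularization of the cone
over $\M^0_{g,k}(\P^n,d)$.
If $g\le1$, then $[\B_{g,k}(\P^n,d)]^{\vir}=[\B^0_{g,k}(\P^n,d)]$.
\end{enumerate}
If instead $1\le a<g$ and $d\ge2$, some fiber of $\V$ has dimension greater than $da+1-g$.
\end{thm}

For $g=1$ there is no restriction on $a$, and by (3) we recover the homology Euler class of \cite{Z1}.

\subsection{General Approach}

The cone jumps for two reasons.
The domain may contain a contracted subcurve of positive genus,
or $f^*\L$ may be special on a subcurve that is not contracted.
The second cause disappears when $a\ge g$.
We remove the first by trading contracted subcurves for singularities.
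In genus one and two this is done in \cite{BCM,RSW,BC} with explicit lists of singularities.
We allow all smoothable ones, so no classification is needed.

The main work is the comparison with stable maps.
After a blowup of the type used in \cite{HL},
the contraction $c:C\lra\bar C$ of the weight-zero components of a weighted nodal curve is a flat family.
We join $Rc_*\O_C$ to $\O_{\bar C}$ by a finite chain of sheaves of dg algebras.
Each of them has a space of maps to $X$, and each step replaces local equations $tw=0$ by $w=0$.
On sheaves this step is a variant of the d\'ecalage of \cite{BO}.
On spaces of maps it is a derived Weil restriction, as in \cite{HKR}.
Localization on a master space computes the change in the virtual class.
We then express each change through spaces $\B_h(X,\beta)$ with $h<g$.
For a threefold, it is a universal multiple of $[\B_h(X,\beta)]^{\vir}$,
and the multiples are determined by the integrals computed in \cite{P}.

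\subsection{Main Results}

For $\gamma=(\gamma_1,\ldots,\gamma_k)\in H^*(X;\Q)^k$, we denote by $\GW_{g,\beta}(\gamma)$
and $\GW^{\red}_{g,\beta}(\gamma)$ the integrals of $\prod\ev_i^*\gamma_i$ over
$[\M_{g,k}(X,\beta)]^{\vir}$ and $[\B_{g,k}(X,\beta)]^{\vir}$, respectively.
Let $\kappa=\langle c_1(T_X),\beta\rangle$.

\begin{thm}\label{comp_thm}
Let $X$ be a smooth projective variety and $\beta\ne0$.
If $\dim X\le2$, then $\GW_{g,\beta}(\gamma)=\GW^{\red}_{g,\beta}(\gamma)$ for all $g$.
If $\dim X=3$, then
\begin{equation}\label{comp_e}
\sum_{g\ge0}\GW_{g,\beta}(\gamma)\,t^{2g}
=\sum_{h\ge0}\GW^{\red}_{h,\beta}(\gamma)\,t^{2h}
\Big(\frac{\sin(t/2)}{t/2}\Big)^{2h-2+\kappa}.
\end{equation}
\end{thm}

For example, the invariants of the quintic threefold of genus at most five and any positive degree
are explicit combinations of Euler numbers of vector bundles.

We can now test the conjectures of \cite{HL,CMMP}, which use only the main component.
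Let $Y\subset\P^n$ be a smooth three-dimensional complete intersection with equations of degree at least two;
we allow $Y=\P^3$.
For $d>2g-2$ and insertions that are powers of the hyperplane class,
let $\GW'_{g,d}$ be the number defined by the Euler class of the cone over $\M^0_{g,k}(\P^n,d)$.
For the quintic with no insertions, we write $N_{g,d}$, $N^{\red}_{g,d}$, and $N'_{g,d}$.
The Hu-Li conjecture \cite{HL} asserts that for each $g$ there are constants $c_h$ such that
\begin{equation}\label{HL_e}
N_{g,d}=\sum_{h=0}^gc_hN'_{h,d}\qquad\text{for all }d>2g-2.
\end{equation}

\begin{thm}\label{low_thm}
(1) For every such $Y$ and $d\ge3$, $\GW'_{2,d}=\GW^{\red}_{2,d}$.
In particular, $N_{2,d}=N'_{2,d}+\frac1{240}N_{0,d}$, and \eqref{HL_e} holds for $g=2$.

(2) For $d\ge5$,
\begin{gather*}
N_{3,d}=N'_{3,d}-\frac1{12}N'_{2,d}+\frac1{6048}N_{0,d}+\Delta_d,\qquad\text{where}\\
\Delta_d=2875\Big(\frac12\sum_{\substack{i+j=d-4\\ i,j\ge1}}ij\,N_{0,i}N_{0,j}-2N_{0,d-4}\Big).
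\end{gather*}
No choice of constants makes \eqref{HL_e} true for $g=3$.

(3) For $Y=\P^3$, with five points and ten lines as insertions, $\GW^{\red}_{3,5}=\GW'_{3,5}+10$.
\end{thm}

By (3), the conjecture of \cite{CMMP} that the numbers $\GW'$ of a Fano threefold
satisfy \eqref{comp_e} also fails in genus three.

It is natural to ask for a hyperplane property with no bound on the genus.
This is incompatible with \eqref{comp_e}.
By \cite{Ka,FP}, the quintic has
$$\sum_gN_{g,2}\,t^{2g-2}=\frac{609250}{v^2}+\frac{2875}{2v^2(4-v^2)},\qquad v=2\sin(t/2).$$
Thus \eqref{comp_e} forces $N^{\red}_{g,2}=2875/2^{2g+3}$ for all $g\ge1$;
the value $2875/32$ for $g=1$ agrees with \cite[Table 1]{LZ}.
The expected dimension of the space of degree-two maps to $\P^4$ is $11-g$.
So for $g\ge12$ these nonzero numbers are not integrals over any virtual class of that space.
We do not determine whether some substitute for $e(\V)$ works on the quintic for $6\le g\le 11$.
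We also do not treat non-integrable almost complex structures, which \cite[Theorem 1.2]{Z1} allows,
although for threefolds \eqref{comp_e} shows that the reduced invariants are symplectic invariants.

Section~\ref{prelim_sec} contains the proof of Theorem~\ref{euler_thm}.
In Section~\ref{comp_sec} we deduce Theorem~\ref{comp_thm} from Proposition~\ref{wall_prp},
which is proved in Section~\ref{wall_sec}.
Theorem~\ref{low_thm} is proved in Section~\ref{low_sec}.

\section{Preliminaries}\label{prelim_sec}

\subsection{Notation}

We work over $\C$ and use rational coefficients.
A \emph{curve} is a reduced connected projective scheme of dimension one,
and its genus is the arithmetic genus.
Families of curves are flat and proper.
Spaces of maps carry their natural derived structures.
Chow groups and properness refer to their classical truncations.

A morphism is \emph{quasi-smooth} if it is locally of finite presentation
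and its tangent complex is perfect of amplitude $[0,1]$.
A derived Deligne-Mumford stack $M$ that is quasi-smooth over an integral Artin stack $S$
has a virtual class \cite{BF,Ma,STV}.
We use the following standard facts.
\begin{enumerate}
\item[(F1)] If $S'\lra S$ is a projective generically finite morphism of degree $m$ between integral stacks,
then $[M\times_SS']^{\vir}$ pushes forward to $m[M]^{\vir}$ \cite{Co,HW}.
\item[(F2)] A quasi-smooth morphism $i:M'\lra M$ has a virtual pullback $i^!$.
It commutes with proper pushforward and Chern classes, and $i^![M]^{\vir}=[M']^{\vir}$ \cite{Ma,Kh}.
If $M'$ is the derived zero locus of a section of a vector bundle $E$,
then $i_*[M']^{\vir}=e(E)\cap[M]^{\vir}$.
\item[(F3)] If $\C^*$ acts on a quasi-smooth Deligne-Mumford stack and the virtual normal bundle of the fixed locus $F$
is a global two-term complex $N^{\vir}$, then the equivariant virtual class is the pushforward of
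$[F]^{\vir}/e(N^{\vir})$ \cite{GP,CKL}.
\end{enumerate}

The virtual classes with marked points are flat pullbacks of those without,
so we take $k=0$ from now on.
For a family of curves $\pi:C\lra T$ with a map $f:C\lra X$,
let $\tau(\gamma)=\pi_*f^*\gamma\in H^*(T)$.
The invariants of Theorem~\ref{comp_thm} are the integrals of $\prod\tau(\gamma_i)$.
A \emph{geometric class} is a product of classes $\tau(\gamma)$
and of classes pulled back from the Chow variety $\mathrm{Ch}(X,\beta)$.
Geometric classes commute with base change.
They do not change if $f$ is composed with a map of families that has degree one
over each component of each fiber.

\subsection{The Structure of the Moduli Space $\B_g(X,\beta)$}\label{B_subs}

By \cite{AK}, the stack of finite maps from reduced schemes to a projective variety,
with fixed Hilbert polynomial and degree sequence, is proper with finite stabilizers.
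Our space $\B_g(X,\beta)$ is a closed substack of it, and so is a proper Deligne-Mumford stack.
It is also open in the stack of all maps from the universal curve over $\R_g$ to $X$.
Hence it is quasi-smooth over $\R_g$, with tangent complex $R\pi_*f^*T_X$.
Since $\R_g$ is integral of dimension $3g-3$, we obtain a virtual class of dimension
$$\kappa+(\dim X-3)(1-g).$$
The construction applies to smooth projective families of targets,
which gives deformation invariance by (F2).

\begin{lmm}\label{van_lmm}
Let $f:C\lra\P^n$ be a finite map from a curve of genus $g$, let $L=f^*\O(1)$, and let $a\ge1$.
If $H^1(C,L^a)\ne0$, there is a connected subcurve $Z\subset C$ with an injection $L^a|_Z\lra\omega_Z$, and
$$2a\le a\deg L|_Z\le2g(Z)-2\le 2g-2.$$
\end{lmm}

\begin{proof}
Serre duality gives a nonzero map $L^a\lra\omega_C$.
Since $\omega_C$ is torsion-free, its image is the restriction of $L^a$ to a subcurve.
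Let $Z$ be a connected component of this subcurve.
Then $L^a|_Z$ injects into $\mathcal Hom(\O_Z,\omega_C)=\omega_Z$.
Comparing Euler characteristics gives the middle inequality.
The last one holds because $H^1(\O_C)\lra H^1(\O_Z)$ is onto.
If $\deg L|_Z=1$, then $Z$ maps isomorphically onto a line, which contradicts the middle inequality.
\end{proof}

If $a\ge g$, the lemma gives $R^1\pi_*f^*\L=0$, which proves Theorem~\ref{euler_thm}(1).
Spaces of maps preserve fiber products in the target.
Thus $\B_g(Y,d)$ is the derived zero locus of the section of $\V$ given by the equations of $Y$,
and (2) follows from (F2).
For the last claim of the theorem, take a smooth genus-$g$ double cover $Z$ of a line
and, if $d>2$, attach a rational curve of degree $d-2$ at one node.
Since $\omega_Z=L^{g-1}|_Z$, we have $H^1(Z,L^a)\neq0$ for $a<g$, and so $H^1(C,L^a)\ne0$.

Wherever $H^1(C,L)=0$, the Euler sequence shows that $\B_g(\P^n,d)$ is smooth over $\R_g$.
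There it coincides with $\B^0_g(\P^n,d)$, and its virtual class is its fundamental class.
By Lemma~\ref{van_lmm}, this is the case everywhere if $g\le1$.

\subsection{Contractions}\label{contr_subs}

Fix $g$ and $d\ge1$.
Let $\W$ be the stack of genus-$g$ nodal curves with nonnegative integer weights on their components,
of total weight $d$, such that the dualizing sheaf has positive degree on each component of weight zero.
We call these components \emph{ghosts}.
The stack $\W$ is smooth, connected, of finite type, and \'etale over the stack of nodal curves \cite{Co}.
An ample line bundle $\O_X(1)$ of degree $d$ on $\beta$ determines a quasi-smooth morphism $\M_g(X,\beta)\lra\W$.
For $S\lra\W$, we denote by $\pi:C\lra S$ the family of weighted curves and put
$M_S=\M_g(X,\beta)\times_\W S$.

A \emph{contraction over $S$} is a family of curves $\Si\lra S$ with a surjective morphism $C\lra\Si$ over $S$
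that has connected fibers, sends ghosts to points, and is an isomorphism away from the images of the ghosts.
Let $M(\Si)$ be the space of maps from the fibers of $\Si$ to $X$ of class $\beta$
whose degrees on the components are the weights.
It is quasi-smooth over $S$.

\begin{lmm}\label{closed_lmm}
The morphism $M(\Si)\lra M_S$ is a closed immersion.
In particular, $M(\Si)$ is a proper Deligne-Mumford stack if $S$ is projective over $\W$.
\end{lmm}

\begin{proof}
The map $c:C\lra\Si$ is an isomorphism over a fiberwise dense open subset, and the fibers of $\Si$ are reduced.
So $\O_\Si\lra c_*\O_C$ is injective after any classical base change,
and our morphism is a monomorphism on truncations.
It remains to check the valuative criterion.
Over a discrete valuation ring with uniformizer $t$, let $f:C\lra X$ descend to $\Si$ over the generic point.
It is constant on the fibers of $c$.
The pullback $u\in c_*\O_C$ of a local function on $X$ satisfies $t^mu\in\O_\Si$ for some $m$.
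If $m>0$, then $t^mu$ vanishes on the special fiber of $C$, hence on that of $\Si$,
and so $t^{m-1}u\in\O_\Si$.
Thus $u\in\O_\Si$, and $f$ descends.
\end{proof}

\begin{lmm}\label{contr_lmm}
Let $S\lra\W$ be a morphism from an integral stack of finite type.
There is a canonical morphism $c:C\lra\bar C$ over $S$ that collapses exactly the ghosts and has $c_*\O_C=\O_{\bar C}$.
The direct image $\G_S$ on $S$ of $R^1c_*\O_C$ is coherent and commutes with base change.
If all nonzero Fitting ideals of $\G_S$ are invertible, then $\bar C$ is a contraction,
its fibers are smoothable of genus $g-\rk\G_S$,
and it commutes with dominant base change between integral stacks.
\end{lmm}

\begin{proof}
Locally on $S$, choose a relative divisor $H$ in the smooth locus of $C$ that meets exactly the components of positive weight.
The maps $R^1\pi_*\O((m-1)H)\lra R^1\pi_*\O(mH)$ are onto, and hence are isomorphisms for large $m$.
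It follows that $\O(mH)$ is then relatively generated.
We put $\bar C=\operatorname{Proj}\bigoplus_m\pi_*\O(mH)$.
This is independent of $H$ and commutes with flat base change, so it is defined over $S$.
The complement of $H$ in $\bar C$ is affine over $S$, with ring $\varinjlim\pi_*\O(mH)$.
Also $\G_S=R^1\pi_*\O(mH)$ for large $m$, and this commutes with base change.

Represent $R\pi_*\O(mH)$ by a matrix $\phi:\O^p\lra\O^q$.
Its ideals of minors are the Fitting ideals of $\G_S$.
If they are invertible or zero, then locally one entry divides all the others,
and row and column operations make $\phi$ diagonal by induction, each diagonal entry dividing the next.
Thus $\pi_*\O(mH)=\ker\phi$ is a direct summand of $\O^p$ and commutes with dominant base change.
Its fiber at $s$ injects into $H^0(C_s,\O(mH))$.
In the limit, $\bar C$ is flat over $S$ and $\O_{\bar C_s}\lra c_*\O_{C_s}$ is injective.
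So the fibers of $\bar C$ are reduced.
The geometric generic fiber has genus $g-\rk\G_S$,
and its singularities are unions of coordinate axes.
Such a curve is smoothable, and therefore so are all the fibers.
\end{proof}

The sheaf $\G_\W$ vanishes over the smooth curves.
We apply functorial principalization \cite{Ko} to the product of its Fitting ideals.
This gives a projective morphism
\begin{equation}\label{S_e}
S\lra\W
\end{equation}
that is an isomorphism over the smooth curves, with $S$ smooth and connected,
such that the Fitting ideals of $\G_S$ define divisors with smooth irreducible components.
By Lemma~\ref{contr_lmm}, we obtain a contraction $\bar C$ of genus $g$, and thus morphisms
$$\M_g(X,\beta)\longleftarrow M(\bar C)\lra\B_g(X,\beta).$$
Both are proper by Lemma~\ref{closed_lmm}, and are isomorphisms over the maps with smooth domains.

Let $X=\P^n$ and $d>2g-2$.
The closure in $M(\bar C)$ of the maps with smooth domains is birational to both main components.
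Over it, $\V$ injects fiberwise into the cone of the spaces $H^0(C,f^*\L)$, and generically equals this cone.
So $\V$ is a desingularization in the sense of \cite[Subsection 1.2]{Z1} and \cite{HL}.
This completes the proof of Theorem~\ref{euler_thm}.
It also shows that the numbers $\GW'_{g,d}$ are integrals of $e(\V)$ over $[\B^0_{g,k}(\P^n,d)]$
when the equations have degree at least $g$.

\section{Proof of Theorem~\ref{comp_thm}}\label{comp_sec}

\subsection{The Global Structure of the Virtual Class}

Let $S$ be as in \eqref{S_e}.
The key ingredient is the following formula, which is valid in any dimension.

\begin{prp}\label{wall_prp}
There is a finite list of triples $(D,\Si,\cH)$, independent of $X$, with the following properties.
In each triple, $D\subset S$ is a smooth connected divisor in the support of $\G_S$,
$\Si$ is a contraction over $D$, and $\cH$ is a coherent sheaf on $\Si$
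that is flat over $D$ and supported on the images of the ghosts.
For every $X$ and $\beta$,
\begin{equation}\label{wall_e}
[M_S]^{\vir}=[M(\bar C)]^{\vir}
+\sum_{(D,\Si,\cH)}\Big\{\frac{c(\Ob)}{1+\delta}\Big\}_{\rho-1}\cap[M(\Si)]^{\vir}
\quad\text{in }A_*(M_S),
\end{equation}
where $\delta=c_1(\O_S(D))$, $\Ob$ is the vector bundle $\pi_*(\cH\otimes f^*T_X)$, and $\rho=\rk\Ob$.
\end{prp}

By (F1), the left side pushes forward to $[\M_g(X,\beta)]^{\vir}$.
In the next subsection we evaluate geometric classes on the right side.

\subsection{The Boundary Terms}

The curves $\Si$ in \eqref{wall_e} need not be smoothable.
We first replace them by smoothable ones.
A \emph{tautological term of genus $h$} is a class $\alpha\cap[M(\Si')]^{\vir}$ of the following form.
The contraction $\Si'$ has smoothable fibers of genus $h$ and is defined over an integral stack $D'$ projective over $\W$.
The class $\alpha$ is a homogeneous polynomial in the Chern classes of vector bundles on $D'$
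and of the bundles $\ev_{x_j}^*T_X$, for some sections $x_j$ of $\Si'$.
These data may depend on $\dim X$, but not otherwise on $X$.

\begin{lmm}\label{taut_lmm}
Each summand in \eqref{wall_e} is the pushforward of a tautological term of some genus $h<g$.
\end{lmm}

\begin{proof}
By (F1), we may replace $D$ by a projective generically finite cover $D'$ and divide by its degree.
We first normalize $D$ in a finite cover that labels the connected components of the ghost locus of the generic fiber.
We then blow up so that $D'$ is smooth and Lemma~\ref{contr_lmm} applies.
Let $\Si'$ be the contraction given by that lemma.
Its genus is less than $g$, because $D$ lies in the support of $\G_S$.

The map $C\lra\Si$ factors through a finite bijective morphism $\Si'\lra\Si$.
The map $\O_\Si\lra\O_{\Si'}$ is fiberwise injective,
so its cokernel is flat over $D'$ and has finite support.
The labelled ghosts give generic sections $x_j$ of $\Si'$.
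They extend over $D'$, since $D'$ is normal and the image of the ghost locus is finite over $D'$.

Over a dense open subset of $D'$, consider the subalgebras
$\O_\Si+\prod_j I_{x_j}^{n_j}\subset\O_{\Si'}$, where $I_{x_j}$ is the ideal of $x_j$ in $\O_{\Si'}$.
We start from $n_j=1$ for all $j$ and raise one exponent at a time.
This gives a finite chain from $\O_{\Si'}$ down to $\O_\Si$.
If $\O_2\subset\O_1$ is a step at which $n_j$ is raised, the projection
$\partial:\O_1\lra Q=\O_1/\O_2$ satisfies
\begin{equation}\label{leib_e}
\partial(uv)=u(x_j)\,\partial v+v(x_j)\,\partial u,
\end{equation}
because the product of two elements of $\O_1$ vanishing at $x_j$ lies in $\O_2$.
In the same way, powers of the ideals of the $x_j$ in $\O_\Si$ give a filtration of $\cH$
such that $\O_\Si$ acts on each quotient through some $x_j$.

We replace $D'$ by a resolution of the closure of these two flags in the corresponding flag bundles.
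The filtrations then extend over $D'$ with locally free quotients.
The algebra and module structures and \eqref{leib_e} persist, as they are closed conditions.
In particular, $\Ob$ is an iterated extension of bundles $Q'\otimes\ev_{x_j}^*T_X$ with $Q'$ pulled back from $D'$.

The algebras in the chain define contractions.
By \eqref{leib_e}, one step is a fiber product
$$\O_2=\O_1\times_{\O_{D'}\oplus Q}\O_{D'},$$
where $\O_{D'}\oplus Q$ is the square-zero extension, onto which $\O_1$ surjects.
Hence $M(\Spec\O_2)$ is the derived zero locus in $M(\Spec\O_1)$ of the section
$\partial\circ f^*$ of $Q\otimes\ev_{x_j}^*T_X$.
By (F2), $[M(\Si)]^{\vir}$ pushes forward to the product of the Euler classes of these bundles
capped with $[M(\Si')]^{\vir}$.
\end{proof}

We call $\O_X(1)$ \emph{sufficiently ample} if it is $A^m$, where $A$ is very ample, $m>g$,
and $T_X\otimes A^{m-g-1}$ is globally generated.
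Every sufficiently high power of a very ample bundle has this property.

\begin{lmm}\label{push_lmm}
Suppose that $\O_X(1)$ is sufficiently ample, and consider a tautological term of genus $h\le g$.
If its dimension exceeds the virtual dimension of $\B_h(X,\beta)$, its pushforward to $\B_h(X,\beta)$ is zero.
If the dimensions are equal, the pushforward is $c\,[\B_h(X,\beta)]^{\vir}$,
where $c$ depends on $(X,\beta)$ only through $\dim X$ and $\kappa$.
\end{lmm}

\begin{proof}
The sections of $\O_X(1)$ and of $T_X(1)$ embed $X$ in a product $W=\P^N\times\mathrm{Gr}$
of a projective space and a Grassmannian.
The bundle $T_X$ extends to a bundle $\mathcal T$ on $W$,
and $T_W|_X$ is a quotient of a sum of copies of $A^{g+1}$.
Let $T\subset\B_h(W,\beta)$ be the open substack of maps that are finite over $\P^N$ and have $H^1(f^*T_W)=0$.
It is smooth over $\R_h$, and so is reduced and pure-dimensional.
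By Lemma~\ref{van_lmm}, there is a morphism $i:\B_h(X,\beta)\lra T$.
It is quasi-smooth, because $H^1$ also vanishes for the normal bundle of $X$.

Let $T'\subset T\times_{\R_h}D'$ be the open substack on which the degrees in $\P^N$ are the weights.
It is smooth over $D'$.
The projection $p:T'\lra T$ is a base change of the morphism from the space $M(\Si')$ for the target $\P^N$ to $\B_h(\P^N,d)$.
So it is proper by Lemma~\ref{closed_lmm}.
We have $M(\Si')=\B_h(X,\beta)\times_TT'$, and $\alpha$ extends to $T'$ by means of $\mathcal T$.
By (F2), the pushforward in question is
$$i^!\,p_*\big(\alpha\cap[T']\big),\qquad\text{while}\qquad[\B_h(X,\beta)]^{\vir}=i^![T].$$
In the first case, $p_*(\alpha\cap[T'])$ has dimension greater than $\dim T$ and vanishes.

In the second case, it is a combination of the irreducible components of $T$.
The coefficient of a component is the degree of $\alpha$ on the fiber $F$ of $p$ over its general point $f:Z\lra W$.
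Since $T$ is smooth over $\R_h$, the curve $Z$ is a general smooth curve,
and $F$ is the fiber of $D'\lra\R_h$ over $Z$.
The sections give maps $x_j:F\lra Z$, and
$$\ev_{x_j}^*c(\mathcal T)|_F=1+\kappa\,x_j^*[\mathrm{pt}]\in H^*(F).$$
Thus the coefficient is the same for all components and depends only on $\kappa$ and the tautological data.
\end{proof}

\subsection{The Coefficients}

The class $[M(\bar C)]^{\vir}$ is a tautological term of genus $g$ with $\alpha=1$.
Its constant $c$ is $1$, since $S\lra\R_g$ is an isomorphism over the smooth curves.
If $\dim X\le2$, the virtual dimension of $\B_h(X,\beta)$ is strictly increasing in $h$.
So the other terms of \eqref{wall_e} contribute nothing to the integral of a geometric class,
which proves the first claim of Theorem~\ref{comp_thm}.

If $\dim X=3$, all virtual dimensions equal $\kappa$, and we may assume that $\kappa\ge0$.
Proposition~\ref{wall_prp} and the two lemmas give constants $c_{g,h}(d,\kappa)$ such that
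\begin{equation}\label{univ_e}
[\M_g(X,\beta)]^{\vir}=[\B_g(X,\beta)]^{\vir}+\sum_{h<g}c_{g,h}(d,\kappa)\,[\B_h(X,\beta)]^{\vir}
\end{equation}
after pairing with any geometric class.
In particular, \eqref{univ_e} holds in $H_{2\kappa}(\mathrm{Ch}(X,\beta))$.
This applies to every threefold with a sufficiently ample polarization of degree $d$ on $\beta$.

For each $h<g$, take a smooth curve $Z$ of genus $h$ and a sum $N$ of general line bundles on $Z$
of degrees $h-1$ and $h-1+\kappa$.
Then $H^1(N)=0$ and $h^0(N)=\kappa$.
Let $X_h$ be the projective completion of $N$ and $\beta_h$ the class of the zero section,
so that $\langle c_1(T_{X_h}),\beta_h\rangle=\kappa$.
We choose $d$ so divisible that $X,X_0,\ldots,X_{g-1}$ all have sufficiently ample polarizations of degree $d$.

The cycles of class $\beta_h$ contained in the total space of $N$ are the sections of $N$.
They form an open subset $U\cong\C^\kappa$ of the Chow variety.
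We restrict \eqref{univ_e} for $X_h$ to the Borel-Moore homology of $U$.
A finite map of degree one from a curve to a smooth curve is an isomorphism.
So over $U$ the space $\B_{h'}$ is empty for $h'\neq h$, and is $U$ itself, with no obstruction, for $h'=h$.
The space of stable maps over $U$ is $\M_g(Z,1)\times U$, with the additional obstruction bundle $R^1\pi_*f^*N$.
Therefore
$$c_{g,h}(d,\kappa)=\int_{[\M_g(Z,1)]^{\vir}}e(R^1\pi_*f^*N).$$
By \cite[Theorem 3]{P}, this integral is the coefficient of $t^{2(g-h)}$ in
$\big(\sin(t/2)/(t/2)\big)^{2h-2+\kappa}$.
This proves \eqref{comp_e}.

\section{A Wall-Crossing Construction}\label{wall_sec}

\subsection{Modifying the Structure Sheaf}

In this section, an algebra is a commutative dg algebra, not necessarily connective.
Fiber products and restrictions of algebras are derived.
Let $S$ be the stack \eqref{S_e}, or a smooth connected stack flat over it, and let $\A_0=Rc_*\O_C$.

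Let $R$ be a connective algebra over $S$.
A point $f\in M_S(R)$ is constant on the fibers of $c$.
So it is given by a continuous map $\bar f:|\bar C_R|\lra|X|$
and a homomorphism $\bar f^{-1}\O_X\lra\A_{0,R}$ of sheaves of algebras.
For a quasi-coherent $\O_{\bar C}$-algebra $\A$ with a map to $\A_0$, we define $M(\A)(R)$
to be the space of points $f\in M_S(R)$ together with a lift of this homomorphism to $\A_R$.
Thus $M(\A_0)=M_S$.
For any contraction $\Si$ lying between $C$ and $\bar C$ over a base $D\lra S$,
the map $\Si\lra\bar C_D$ is a universal homeomorphism,
and the same definition applied to $\O_\Si$ gives $M(\Si)$.

We call $\A$ \emph{admissible} if it has the following properties.
\begin{enumerate}
\item[(A1)] $\cH^0(\A)=\O_{\bar C}$, the map $\cH^1(\A)\lra\cH^1(\A_0)$ is injective,
and the other cohomology sheaves vanish.
\item[(A2)] For each geometric point $s$ of $S$, the complex $\A_s$ lies in degrees $0$ and $1$,
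and $\cH^0(\A_s)\lra c_*\O_{C_s}$ is injective.
\item[(A3)] $M(\A)\lra M_S$ is a closed immersion, locally of finite presentation.
\end{enumerate}
The algebra $\A_0$ is admissible.
If $\A$ is admissible, lifts of a point of $M(\A)$ to a trivial square-zero extension are derivations from $\bar f^{-1}\O_X$.
So the tangent complex of $M(\A)$ over $S$ is
$R\pi_*(\bar f^{-1}T_X\otimes_{\bar f^{-1}\O_X}\A)$.
It has amplitude $[0,1]$ by (A2), since $\cH^1(\A_s)$ has finite support.
Thus $M(\A)$ is quasi-smooth over $S$.

Let $D\subset S$ be an effective Cartier divisor such that $\cH=\cH^1(\A|_D)$ is flat over $D$.
By (A2), $\cH^0(\A|_D)$ is then flat as well, and both sheaves commute with base change.
Also by (A2),
$$\Si=\Spec_{\bar C_D}\cH^0(\A|_D)$$
has reduced fibers and is a contraction over $D$.
The sheaf $\cH$ is an $\O_\Si$-module.
The truncation $\O_\Si\lra\A|_D$ is a map of algebras, with cone $\cH[-1]$.
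We define the \emph{modification of $\A$ along $D$} by
$$\A'=\A\times_{\A|_D}\O_\Si.$$
It fits into an exact triangle
\begin{equation}\label{tri_e}
\A'\lra\A\lra\cH[-1].
\end{equation}

\begin{lmm}\label{mod_lmm}
(1) The morphism $M(\Si)\lra M(\A)|_D$ is an isomorphism on classical truncations.
Its tangent complex is $\Ob[-2]$, where $\Ob=\pi_*(\cH\otimes f^*T_X)$.

(2) The algebra $\A'$ is admissible, and $\cH^1(\A')=I_D\cdot\cH^1(\A)$.
\end{lmm}

\begin{proof}
(1) If $R$ is an ordinary ring over $D$, then $\O_{\Si_R}=\tau^{\le0}\A_R$ by flatness.
Every homomorphism from the connective algebra $\bar f^{-1}\O_X$ to $\A_R$ factors uniquely through this truncation.
The tangent complex is read off from the cone of $\O_\Si\lra\A|_D$.

(2) Property (A1) and the formula for $\cH^1(\A')$ follow from \eqref{tri_e}.
The sheaf $\cH$ has Tor-dimension at most one over $S$, so the derived fibers of $\cH[-1]$ lie in degrees $0$ and $1$.
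The last map in \eqref{tri_e} is onto on $\cH^1$ in each fiber.
This gives (A2).

For a stack $P$ over $D$, let $\Res P$ be its Weil restriction to $S$,
so that $(\Res P)(R)=P(R\otimes_{\O_S}\O_D)$.
This functor preserves fiber products.
The definition of $\A'$ gives
\begin{equation}\label{res_e}
M(\A')=M(\A)\times_{\Res(M(\A)|_D)}\Res M(\Si).
\end{equation}
Locally, the morphism in (1) is a map of connective algebras $B\lra B'$
that is an isomorphism on $\pi_0$ and has cotangent complex $(B')^\rho[2]$.
By the Hurewicz theorem for the cotangent complex \cite[Subsection 7.4.3]{Lu},
a basis of this module lifts to $\rho$ classes in $\pi_1B$ with null-homotopies in $B'$.
The algebra obtained from $B$ by killing these classes maps to $B'$,
isomorphically on $\pi_0$ and with zero cotangent complex, and so is equivalent to $B'$.
In other words, locally
$$M(\Si)=M(\A)|_D\times_\Omega D,\qquad\text{where}\quad\Omega=D\times_{\mathbb A^\rho_D}D.$$
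Let $t$ be a local equation of $D$.
The space $(\Res\Omega)(R)$ is the fiber of $t:R^\rho\lra R^\rho$.
Hence $\Res\Omega$ is the derived scheme $\{tw=0\}\subset\mathbb A^\rho_S$,
and $\Res D\lra\Res\Omega$ is the inclusion of $\{w=0\}$.
By \eqref{res_e}, $M(\A')\lra M(\A)$ is locally a base change of this inclusion.
This proves (A3).
\end{proof}

\subsection{The Master Space}

\begin{lmm}\label{step_lmm}
Let $\A$, $D$, and $\A'$ be as above, with $D$ smooth and connected.
Let $\delta=c_1(\O_S(D))$ and $\rho=\rk\Ob$. Then
$$[M(\A)]^{\vir}-[M(\A')]^{\vir}=\Big\{\frac{c(\Ob)}{1+\delta}\Big\}_{\rho-1}\cap[M(\Si)]^{\vir}
\quad\text{in }A_*(M_S).$$
\end{lmm}

\begin{proof}
Let $\hat S$ be the blowup of $S\times\P^1$ along $D\times0$, with exceptional divisor $E$.
It is smooth, and is flat and projective over $S$.
We let $\C^*$ act on $\P^1$, and denote by $z$ the equivariant Chern class of $T_0\P^1$.
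The pullback of $\A$ to $\hat S$ is admissible, and its first cohomology sheaf along $E$ is the pullback $\cH_E$ of $\cH$.
Let $\hat\A$ be its modification along $E$.
This construction is equivariant.
By Lemma~\ref{mod_lmm}, $\hat M=M(\hat\A)$ is a quasi-smooth invariant closed substack of $M_S\times_S\hat S$.
In particular it is proper over $M_S$, on which the action is trivial.
Its fixed locus lies over the three components of the fixed locus of $\hat S$.

The first component is $S\times\infty$, which misses $E$.
The fixed locus over it is $M(\A)$, and the normal bundle has Euler class $-z$.

The second is the proper transform of $S\times0$.
It meets $E$ transversally in $D$, so $\hat\A$ restricts to $\A'$ on it.
The fixed locus is $M(\A')$, and the normal bundle has Euler class $z-\delta$.

The third is a section $D_0\cong D$ of $E$.
Its normal bundle has Chern roots $z$ and $\delta-z$, and $\O(E)|_{D_0}$ is the character $\C_z$.
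The derived restriction of $\cH_E$ to $D_0$ has $\mathrm{Tor}_0=\cH$ and $\mathrm{Tor}_1=\cH\otimes\C_{-z}$.
Thus \eqref{tri_e} gives an exact sequence
$$0\lra\cH^0(\hat\A|_{D_0})\lra\O_\Si\lra\cH\otimes\C_{-z}\lra\cH^1(\hat\A|_{D_0})\lra0.$$
The middle map is zero, since it is equivariant and its source and target have different weights.
The argument of Lemma~\ref{mod_lmm}(1) now gives an equivariant morphism $M(\Si)\lra\hat M|_{D_0}$, with the trivial action on $M(\Si)$.
It is an isomorphism on truncations, and its tangent complex $\Ob\otimes\C_{-z}[-2]$ has no fixed part.
So the fixed locus over $D_0$ is $M(\Si)$, with its own obstruction theory.
Its virtual normal bundle is a complex $N_{D_0/\hat S}\lra\Ob\otimes\C_{-z}$.

By (F3), the pushforward of the equivariant virtual class of $\hat M$ to $M_S$ is
$$\frac{[M(\A)]^{\vir}}{-z}+\frac{[M(\A')]^{\vir}}{z-\delta}
+\frac{e(\Ob\otimes\C_{-z})}{z(\delta-z)}\cap[M(\Si)]^{\vir}.$$
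This pushforward is a polynomial in $z$, so the coefficient of $z^{-1}$ is zero.
The coefficient of $z^{-1}$ in the last fraction is $\sum_{j\ge1}(-\delta)^{j-1}c_{\rho-j}(\Ob)$,
which gives the lemma.
\end{proof}

We now prove Proposition~\ref{wall_prp}.
We start with $\A=\A_0$ and keep track of the direct image $\G$ of $\cH^1(\A)$ on $S$.
By the proof of Lemma~\ref{contr_lmm}, $\G$ is locally of the form
$$\O/(a_1)\oplus\ldots\oplus\O/(a_l),\qquad a_1\,|\,a_2\,|\ldots|\,a_l\ne0,$$
where the components of the divisors of the $a_j$ are among the smooth divisors in \eqref{S_e}.
Suppose that $\G\ne0$, and let $l$ be the largest dimension of a fiber of $\G$.
Near a point where it is attained, the locus where it is attained is $\{a_1=0\}$.
Let $D$ be an irreducible component of this locus.
It is a smooth divisor and $\G|_D$ is locally free of rank $l$, so we can modify $\A$ along $D$.

By Lemma~\ref{mod_lmm}(2), this divides every $a_j$ by the equation of $D$.
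So $\G$ keeps its form, and the effective divisor of $a_1\cdots a_l$ decreases by $lD$.
After finitely many steps $\G=0$, and then $\A=\O_{\bar C}$ and $M(\A)=M(\bar C)$.
None of these choices involves $X$.
Adding up the formulas of Lemma~\ref{step_lmm} gives \eqref{wall_e}.

\section{The Main Component in Genus Two and Three}\label{low_sec}

\subsection{Special Maps}

Let $Y$ be as in Theorem~\ref{low_thm}, and let $\V$ be the sum of the bundles associated with its equations.
We take $g=2$, or $g=3$ with $Y$ the quintic or $\P^3$.
Let $d>2g-2$ and $\B=\B_g(\P^n,d)$.
We may assume that $\kappa\ge0$ and, by the divisor equation,
that the insertion $\psi$ is a product of classes $\tau(H^j)$ with $j\ge2$, of total degree $\kappa$.
Here $H$ is the hyperplane class.
By Theorem~\ref{euler_thm},
\begin{equation}\label{diff_e}
\GW^{\red}_{g,d}-\GW'_{g,d}=\big\langle\psi\cdot e(\V),[\B]^{\vir}-[\B^0]\big\rangle.
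\end{equation}
By the end of Subsection~\ref{B_subs}, the class $[\B]^{\vir}-[\B^0]$ is supported on the closed subset
$\cS\subset\B$ where $H^1(C,f^*\O(1))\ne0$.

We call a map $f$ \emph{thin} if it factors through a finite surjection $C\lra C'$
onto a singular curve of genus at most one, with $C'\lra\P^n$ finite.

\begin{lmm}\label{class_lmm}
Every point of $\cS$ is thin, unless $g=3$ and $f$ embeds a subcurve of $C$ as a plane quartic.
\end{lmm}

\begin{proof}
Let $Z$ be the subcurve given by Lemma~\ref{van_lmm} with $a=1$, and let $\bar Z$ be its reduced image.
Then $2\le g(Z)\le g$, and $Z\ne C$ since $d>2g-2$.
As $h^0(Z,f^*\O(1))\le g(Z)$, the curve $\bar Z$ is a line if $g(Z)=2$,
and is a plane curve of degree at most four if $g(Z)=3$.
If it is a quartic, then $Z\lra\bar Z$ is birational between curves of the same genus, and so is an isomorphism.
Otherwise $f$ factors through the pushout $C'=C\sqcup_Z\bar Z$.
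This is a reducible curve of genus $g-g(Z)+g(\bar Z)\le1$.
\end{proof}

\begin{lmm}\label{thin_lmm}
If the geometric generic point of an integral closed substack $\Gamma\subset\B$ is thin,
then $\psi\cdot e(\V)$ has degree zero on every cycle in $\Gamma$.
\end{lmm}

\begin{proof}
Curves of genus at most one are smoothable:
their singularities are unions of coordinate axes,
or transverse unions of axes with an elliptic $m$-fold point \cite[Appendix A]{Sm}.
So the generic map $C'\lra\P^n$ is a point of some $\B'=\B_h(\P^n,d')$ with $h\le1$ and $d'\le d$.
Since $\B'$ is proper, we may replace $\Gamma$ by a normal alteration and assume that
$C'$ extends to a family, given by $q:\Gamma\lra\B'$.
The map $C\lra C'$ extends as well.
Indeed, sections of $\O_{C'}$ are integral over $\O_{\P^n\times\Gamma}$,
and $\O_C$ is integrally closed in its generic fiber, because $\Gamma$ is normal and the fibers are reduced.
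The extension is surjective on fibers.
Hence the pullback of the corresponding bundle $\V'\lra\B'$ is a subbundle of $\V$.

Smooth domains are dense in $\B'$, so
$$\dim q(\Gamma)<\dim\B'=\rk\V'+\kappa d'/d\le\rk\V'+\kappa.$$
We represent $\psi$ by incidence with general linear spaces.
By Kleiman's theorem, the maps in $q(\Gamma)$ that meet all of them form a set of dimension less than $\rk\V'$.
For any cycle $\xi$ on $\Gamma$, the class $q_*(\psi\cdot e(\V/q^*\V')\cap\xi)$ is supported on this set,
because $C$ and $C'$ have the same image.
So $e(\V')$ vanishes on it.
\end{proof}

For $g=2$, these lemmas show that \eqref{diff_e} is zero.
Together with \eqref{comp_e}, this proves Theorem~\ref{low_thm}(1).

\subsection{Plane Quartics with Rational Tails}

Let $g=3$ and $n=4$, with $Y$ a general quintic, and put $b=d-4$.
Suppose that a subcurve $Z\subset C$ is embedded as a quartic in a plane $\Pi$.
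Since $g(Z)=g(C)$, comparing Euler characteristics shows that
the rest of $C$ consists of disjoint genus-zero curves $R_1,\ldots,R_m$,
each meeting $Z$ in one reduced point $x_j$.
Plane quartics in $\P^4$ form a variety $\cQ$ of dimension $20$,
and one-pointed rational maps of degree $i$ have $5i+2$ moduli.
So these maps form a locus of dimension at most $5d-m$, while the virtual dimension of $\B$ is $5d-2$.

Let $\hat\cQ$ be the closure of the locus of reduced quartics in $\cQ\times\B_3(\P^4,4)$,
and let $\pi:\cZ\lra\hat\cQ$ be the pullback of the universal curve from the second factor.
With $\M_i=\M_{0,1}(\P^4,i)$, we put
$$\cS_b=\cZ\times_{\P^4}\M_b,\qquad
\cS_{i,j}=(\cZ\times_{\hat\cQ}\cZ)\times_{\P^4\times\P^4}(\M_i\times\M_j),\quad i+j=b.$$
Contracting the ghosts of the tails and attaching the tails transversally maps these spaces to $\B$.
The first is birational onto its image.
The union of the others, over ordered pairs $(i,j)$, has degree two over its image.
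Points over nonreduced quartics are mapped to thin points, as in the proof of Lemma~\ref{class_lmm}.

By Lemma~\ref{thin_lmm}, in computing \eqref{diff_e} we may remove from $\B$
closed subsets with thin generic points, and closed subsets of dimension less than $5d-2$.
After doing so, we may assume that $\cS$ consists of nodal curves as above with $m=1$ or $m=2$.
We may also assume that the tangent direction of $R_j$ at $x_j$ does not lie in $\Pi$,
since this fails in codimension two.

At such a point, the obstruction space of $\B$ is the cokernel of the map from the first-order deformations of $C$ to
$H^1(C,f^*T_{\P^4})=H^1(Z,T_{\P^4}|_Z)$.
The quotient by the deformations that keep the nodes $x_j$ is
$$H^1(Z,N_{Z/\P^4})=H^1(Z,N_{\Pi/\P^4}|_Z).$$
This space is two-dimensional, as $N_{\Pi/\P^4}|_Z\cong\omega_Z^{\oplus2}$.
The smoothing of $x_j$ acts by the composition
\begin{equation}\label{obs_e}
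T_{x_j}Z\otimes T_{x_j}R_j\stackrel{df}{\lra}T_{x_j}Z\otimes N_{\Pi/\P^4}|_{x_j}
\lra H^1(Z,N_{\Pi/\P^4}|_Z),
\end{equation}
where the second arrow is the coboundary for sections with a simple pole at $x_j$; see \cite[Lemma 2.6]{GHS}.
That arrow is an isomorphism by the residue theorem.

If $m=2$, the two images in \eqref{obs_e} are generically independent.
So $\B$ is generically unobstructed along this locus, which occurs in $[\B]^{\vir}$ with multiplicity one.
If $m=1$, the obstruction space is a line.
The tangent space then has dimension $5d-1=\dim\cS_b$, so $\B$ is smooth and locally equal to $\cS_b$.
Its virtual class there is the first Chern class of the cokernel of \eqref{obs_e}.
This class is $\theta+\psi_1$, where $\psi_1$ is the cotangent class of $\M_b$ and
$$\theta=c_1(R^1\pi_*N_{\Pi/\P^4})+c_1(\omega_\pi)$$
over the reduced quartics.
The class $\theta$ is pulled back from $\cQ\times\P^4$ and so extends to $\cZ$.
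We conclude that
\begin{equation}\label{g3_e}
N^{\red}_{3,d}-N'_{3,d}=\int_{\cS_b}(\theta+\psi_1)\,e(\V)+\frac12\sum_{i+j=b}\int_{\cS_{i,j}}e(\V).
\end{equation}

On these spaces, $\V$ is an extension of the bundle $\V_Z=\pi_*f^*\O(5)$ on $\hat\cQ$
by the bundles $\V_i$ of sections on the tails that vanish at the marked point.
The genus-zero hyperplane property and the divisor and dilaton equations give
$$\ev_*e(\V_i)=\frac{iN_{0,i}}5H^2,\qquad \ev_*\big(\psi_1e(\V_i)\big)=-\frac{2N_{0,i}}5H^3.$$
Thus \eqref{g3_e} equals
\begin{equation}\label{g3b_e}
\frac{N_{0,b}}5\int_\cZ e(\V_Z)\big(bH^2\theta-2H^3\big)
+\frac12\sum_{i+j=b}\frac{ijN_{0,i}N_{0,j}}{25}\int_{\hat\cQ}e(\V_Z)(\pi_*H^2)^2.
\end{equation}

We localize $e(\V_Z)$ to the zero set of the equation of $Y$.
By \cite{Ka}, $Y$ contains $2875$ lines and finitely many conics, all with normal bundle $\O(-1)^{\oplus2}$.
It contains no planes.
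The zeros lying over nonreduced quartics are supported on these lines and conics,
which a general plane misses.
Since every term of \eqref{g3b_e} contains $H^2$, they contribute nothing.

The scheme of plane quartics in $Y$ is isomorphic, by taking the residual line,
to the scheme of pairs consisting of a line $\ell\subset Y$ and a plane containing $\ell$.
It is therefore a disjoint union of $2875$ reduced copies of $\P^2$, of the expected dimension.
All these quartics are reduced, since a multiple line or conic in a plane section
would give a positive subbundle of its normal bundle in $Y$.

Over one copy of $\P^2$, with hyperplane class $h$, the curve $\cZ$ is the blowup of $Y$ along $\ell$.
If $E$ is the exceptional divisor, then
$$h=H-E,\qquad H^3=5,\qquad H^2E=0,\qquad \pi_*H^2=5h,\qquad c_1(\omega_\pi)=E+3h=H+2h.$$
The last formula gives $R^1\pi_*\O(H)=\O(-2h)$.
The bundle $N_{\Pi/\P^4}$ is the tensor product of $\O(H)$ with a rank-two bundle on $\P^2$ whose first Chern class is $h$.
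Hence $c_1(R^1\pi_*N_{\Pi/\P^4})=h-4h$, so that $\theta=E$ and $H^2\theta=0$.
It follows that \eqref{g3b_e} equals $\Delta_d$.
Combining this with \eqref{comp_e} and part (1) gives the formula in Theorem~\ref{low_thm}(2).

For $Y=\P^3$ and $d=5$, the same analysis applies, with $\V=0$ and $N_{\Pi/\P^3}|_Z\cong\omega_Z$.
The quartics with a line attached form a locus of the expected dimension $20$,
which is generically unobstructed by \eqref{obs_e}.
So \eqref{diff_e} counts such curves through five general points and ten general lines.
The plane must contain three of the points, and the attached line the other two.
The quartic then passes through $3+10+1=14$ general points of the plane and is unique.
The count is $\binom52=10$, which proves Theorem~\ref{low_thm}(3).

\subsection{Failure of the Linear Formula}

It remains to rule out \eqref{HL_e} for $g=3$.
We may assume that the $c_h$ are rational, by applying a $\Q$-linear retraction $\C\lra\Q$.
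By \cite{IP}, there are integers $n_{h,m}$, with $n_{0,1}=2875$, such that
$$\sum_gN_{g,d}\,t^{2g-2}=\sum_{k|d}\sum_h\frac{n_{h,d/k}}k\big(2\sin(kt/2)\big)^{2h-2}.$$
Let $p$ be a large prime.
For $g\le3$, the number $N_{g,m}$ is $p$-integral if $g\ge2$ or $p\nmid m$.
The numbers $N_{0,p}$ and $N_{1,p}$ have $p$-adic valuations $-3$ and $-1$, respectively.

Take $d=p+4$.
Then $N_{3,d}$ and the numbers $N'_{h,d}$ with $h\le2$ are $p$-integral.
On the other hand, $\Delta_d$ has valuation $-3$, because of its term $N_{0,p}$, and hence so does $N'_{3,d}$.
Thus $c_3=0$, and \eqref{HL_e} becomes $N_{3,d}=b_0N_{0,d}+b_1N_{1,d}+b_2N_{2,d}$ for some constants $b_h$.
Taking $d=p$ gives $b_0=b_1=0$.
Finally, the genus-two and genus-three mirror formulas proved in \cite{CGL},
whose coefficients are tabulated in \cite{HKQ}, give
$$N_{2,5}>0,\qquad N_{2,6}>0,\qquad N_{3,5}>0,\qquad N_{3,6}<0.$$
So no value of $b_2$ works.
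This completes the proof of Theorem~\ref{low_thm}.

\end{document}
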